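# Polluted bootstrap percolation in all dimensions: Morris's conjecture and the critical scaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bootstrap percolation on $\mathbb Z^d$ with threshold $r$, a density $p$ of initially occupied sites and a density $q$ of closed sites. For all $d>r$ we prove Morris's conjecture: if $q$ is small, an infinite occupied cluster forms for every $p>0$. The occupation time has the same iterated-exponential scale as without pollution. For $r=d$ we show that the critical value of $p$ is of order exactly $q^{1/d}$. We deduce the flipping time of the zero-temperature Glauber evolution of the random field Ising model at weak disorder in every dimension $d\ge2$.

## 1. Introduction

Each site of $\mathbb Z^d$ is independently *closed* with probability $q$, *occupied* with probability $p$, and *empty* otherwise. Closed and occupied sites never change. Under the **standard rule** with threshold $r$, an empty site becomes occupied at the next time step if it has at least $r$ occupied neighbours. Under the **modified rule**, it needs occupied neighbours in at least $r$ different coordinate directions. The standard rule occupies every site that the modified rule does.

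Let $\psi(p,q)$ be the probability that the origin lies in an infinite connected set of eventually occupied sites, and put
$$p_c(q)=\inf\{p:\psi(p,q)>0\}.$$
Let $T\le\infty$ be the time at which the origin becomes occupied. Write $\exp^{(k)}$ for the $k$-fold iterated exponential.

### Previous results

**The case $d>r$.** Morris [Mor, Conjecture 4.6] conjectured that $p_c(q)=0$ for all small $q$. The case $r=1$ is ordinary site percolation. Gravner and Holroyd [GH] proved the case $r=2$. Ding, Yang and Zhuang [DYZ] list all cases $r\ge3$ as open.

**The case $d=r$, standard rule.** Gravner and McDonald [GM] found the critical scaling $q\asymp p^2$ for $d=2$. For $d=3$, Gravner, Holroyd and Sivakoff [GHS] proved that $\psi\to1$ if $p\to0$ and $q=o(p^3/\log^3(1/p))$. For $d\ge4$ no power-law condition for percolation was established. In the other direction, [DYZ, Theorem 1.4], improving on [GHS], states that for each $d\ge2$ there is a constant $c_2$ with
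$$\psi(p,q)=0\quad\text{whenever $p$ is small and } q\ge c_2p^d. \tag{1}$$

**An announcement.** A footnote in [DYZ] reports that Gravner, Hartarsky, Holroyd, Sivakoff and Szabó were writing a proof that $p_c(q)=0$ for small $q$ when $r<d$, and that $p_c(q)=q^{1/d+o(1)}$ when $r=d$. I know of no public version of that work. Theorems 1(c) and 2(a) below go beyond these announced statements.

### New results

**Theorem 1.** *Let $d>r\ge1$ and use either rule. There are $B<\infty$ and $0<q_0<1/B$, depending only on $d$, such that the following hold for $q\le q_0$.*

*(a) For every $p>0$ we have $\psi(p,q)\ge1-Bq$. In particular $p_c(q)=0$.*

*(b) For every $p>0$, almost surely all connected components of never-occupied sites are finite.*

*(c) If $r\ge2$, then as $p\to0$, uniformly in $q\le q_0$,*
$$\mathbb P\Big(\exp^{(r-1)}\big(Bp^{-1/(d-r+1)}\big)<T<\infty\Big)\to0 .$$

Part (a), with ergodicity, proves Morris's conjecture. It is optimal up to the value of $B$, since $\psi\le1-q$. The scale in (c) is that of the unpolluted model (see [CM, BBDM], and [HMT, §1.1] for the formulation in terms of $T$). Pollution can only delay occupation, so (c) is also optimal up to $B$.

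**Theorem 2.** *Let $r=d\ge2$.*

*(a) For the standard rule there is $c_1=c_1(d)>0$ such that $\psi(p,q)\to1$ as $p\to0$ with $q\le c_1p^d$. Hence, by (1),*
$$p_c(q)=\Theta(q^{1/d})\qquad\text{as }q\to0 .$$

*(b) For the modified rule, $\psi(p,q)\to1$ as $p\to0$ with $q=o(p^d/\log^d(1/p))$. Hence $p_c(q)=q^{1/d+o(1)}$.*

Part (a) is new for all $d\ge3$, and part (b) for all $d\ge4$. Some logarithm is needed in (b), at least for $d=2$ [GHLS].

Finally, consider the zero-temperature Glauber evolution of the random field Ising model [DYZ]. Let $(\zeta_x)$ be independent standard Gaussians. All spins start at $-1$, and a parameter $M$ increases from $-\infty$. The spin $\sigma_x$ flips permanently to $+1$ once $\sum_{y\sim x}\sigma_y+M+\varepsilon\zeta_x\ge0$.

Put $M_d=2\sqrt d/(1+\sqrt d)$. By [DYZ, Theorem 1.3], as $\varepsilon\to0$ the probability that $\sigma_0=+1$ at $M$ tends to $0$ if $M<M_d$, and to $1$ if $M>M_d$ and $d\in\{2,3\}$. We settle the case left open there.

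**Corollary 3.** *For every $d\ge2$ and $M>M_d$, we have $\mathbb P(\sigma_0=+1\text{ at }M)\to1$ as $\varepsilon\to0$.*

### Method and credit

The key construction in [GHS] is a perturbed octahedron made of cuboids that point to a common centre. It is obtained as the set reachable by "free" inward steps and "taxed" outward steps, following [DDGHS]. In [GHS] it keeps the occupation out.

We use this construction for the opposite purpose. We enclose *all closed sites* in separated sets of this shape, which we call stars. Slices of stars are stars, and when $r<d$ growth closes up immediately behind a star (Lemma 4). These two facts let Schonmann's induction on the dimension [Sch] run in a polluted environment.

We also use the decomposition of a sparse random set into islands, due to Gács and to Durand, Romashchenko and Shen (see [DRS]), and a nucleation estimate in the style of [AL]. The reduction of threshold $d$ to modified threshold $d-1$ comes from [GHS, §3], and [DYZ] observed that it would apply in all dimensions. We remove its logarithmic loss by a last-passage estimate and by using overlapping blocks.

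### Notation

We write $|\cdot|$ for the $\ell^1$ norm, which is used for distances and diameters unless stated otherwise. Two sets are *apart* if their $\ell^\infty$ distance is at least $2$. Intervals consist of integers.

A *box* is a product of finite nonempty intervals, and its *sides* are their cardinalities. In each direction it has two opposite *faces*, which coincide if that side is $1$. A set *crosses* a box if it contains a nearest-neighbour path in the box that meets two opposite faces. For $X\subset F\times I$, with $I$ an interval, put $X_j=\{y\in F:(y,j)\in X\}$.

## 2. Stars and stable sets

Sections 2–4 use the modified rule. Let $R\subset\mathbb Z^m$ be a box.

For $z\in Z\subset R$, call direction $i$ *exposed* at $z$ if $z+e_i$ or $z-e_i$ lies in $R\setminus Z$. Call $Z$ **$t$-stable off $U$** if every $z\in Z\setminus U$ has fewer than $t$ exposed directions. Each connected component of such a set is again $t$-stable off $U$.

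Given a closed set $C\subset R$ and a set $A$ of *seeds*, run the threshold-$t$ dynamics inside $R$, starting from $(A\cap R)\setminus C$. Let $Z^t(R,C)$ be the set of sites of $R$ that are never occupied, including the closed ones. In particular $Z^0(R,C)=C$. The set $Z^t(R,C)$ is $t$-stable off $C$. By considering the first site of $Z$ to become occupied, we also see that
$$Z\text{ is $t$-stable off }C\ \text{ and }\ Z\cap A\subset C\quad\Longrightarrow\quad Z\subset Z^t(R,C). \tag{2}$$

Call $(R,C)$ **$t$-clear** if $Z^t(R,C)$ does not cross $R$. This property is increasing in $A$ and depends only on $A\cap R$.

**Definition.** A nonempty set $O\subset R$ is a **star** of $R$ with centre $c\in R$ if:

- (S1) whenever $x\in O$ and $y$ is a neighbour of $x$ with $|y-c|<|x-c|$, also $y\in O$;
- (S2) every face of $R$ that meets $O$ contains $c$, and $O$ does not meet two opposite faces.

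A set is **wrapped** in $R$ if it is a union, possibly empty, of stars of $R$ that are pairwise apart. A wrapped set does not cross $R$.

Every $x\in O$ has, in each direction $i$, an *outward neighbour*: a site $x\pm e_i\in R$ that is farther from $c$ than $x$ is. Indeed, if $x_i\ne c_i$, then both neighbours lie in $R$ by (S2). If $x_i=c_i$, then both are farther from $c$, and at least one lies in $R$ by (S2).

**Lemma 4 (layer lemma).** *Let $1\le t<m$, let $U$ be wrapped in $R=F\times I$, and let $j,j'\in I$ be adjacent. Put $V=U_j\cup U_{j'}$.*

*(a) $V$ is wrapped in $F$.*

*Suppose also that $Z\subset R$ is $t$-stable off $U$ and that $Z_j\subset U_j$. Then:*

*(b) $Z_{j'}$ is $(t-1)$-stable off $V$ in $F$.*

*(c) If $Z_{j'}\subset V$, then $Z_{j'}\subset U_{j'}$.*

*Proof.* (a) Let $O$ be a star of $U$. The set $O_j\cup O_{j'}$ is empty, or it satisfies (S1) and (S2) in $F$ with respect to the projection $\bar c$ of the centre. These sets are pairwise apart, because the stars are and $|j-j'|=1$.

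(b) Let $y\in Z_{j'}\setminus V$. Then $(y,j')\in Z\setminus U$ and $(y,j)\notin Z$. So direction $m$ is exposed at $(y,j')$, and fewer than $t-1$ other directions are.

(c) Suppose $Y=Z_{j'}\setminus U_{j'}$ is nonempty. By hypothesis $Y\subset U_j$, so $Y$ meets $O_j$ for some star $O$ of $U$. Choose $y\in Y\cap O_j$ maximising $|y-\bar c|$. Fix $i<m$, and let $(y',j)$ be an outward neighbour of $(y,j)$ in direction $i$.

The site $(y',j')$ is not in $O$, since otherwise (S1) would give $(y,j')\in O$. It is in no other star, since it is at $\ell^\infty$ distance $1$ from $(y,j)\in O$. Thus $y'\notin U_{j'}$.

If $y'\in Z_{j'}$, then $y'\in Y\subset U_j$. The stars are apart, so $y'\in O_j$, contradicting the choice of $y$. Hence $y'\notin Z_{j'}$.

So all $m-1\ge t$ directions $i<m$ are exposed at $(y,j')\in Z\setminus U$. This contradicts stability. ∎

**Lemma 5.** *Let $0\le t<m$ and let $U$ be wrapped in $R$. If $Z$ is $t$-stable off $U$ and does not cross $R$, then $Z\subset U$.*

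*Proof.* We use induction on $t$. The case $t=0$ holds by definition. For $t\ge1$ we may assume that $Z$ is connected. Write $R=F\times I$. Then $Z_j=\emptyset$ for one endpoint $j$ of $I$, and we move through the layers starting from that end.

Suppose $Z_j\subset U_j$, and let $j'$ be the next layer. The set $Z_{j'}$ does not cross $F$. Lemma 4(a,b) and the induction hypothesis give $Z_{j'}\subset U_j\cup U_{j'}$. Lemma 4(c) then gives $Z_{j'}\subset U_{j'}$. ∎

## 3. Wrapping a sparse set

Fix $d\ge2$. All boxes have dimension $m\le d$. Define
$$K=2^{d+3},\qquad a_*=(4K)^d,\qquad \Gamma=100\,d\,(Ka_*)^2,$$
$$\ell_0=1,\qquad \ell_{k+1}=2^k\,\Gamma^2\ell_k .$$
Then $\sum_k\ell_k/\ell_{k+1}=2/\Gamma^2$, $\ \sum_{j<k}\ell_j\le2\ell_k/\Gamma^2$, and $\log\ell_k=O(k^2)$. Implicit constants depend only on $d$. The letter $n$ always denotes one of $1,4,16,\dots$

**Definition.** Let $a\ge1$. A pair $(R,C)$ with $C\subset R$ is an **$(a,n)$-box** if all sides of $R$ lie between $n/a$ and $n$, and $C$ is a union of nonempty sets, called *islands*, such that:

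- each island has a *level* $k\ge0$ with $\Gamma\ell_k\le n$;
- islands of level $k$ have diameter at most $a\ell_k$;
- distinct islands of level $k$ are at distance at least $\ell_{k+1}/a$.

Islands of different levels may be arbitrarily close. If $n<\Gamma$, then $C=\emptyset$.

**Lemma 6 (wrapping).** *Let $(R,C)$ be an $(a,n)$-box with $a\le a_*$, and put $b=Ka$. There is a set $U\supset C$, wrapped in $R$, whose stars can be given levels so that:*

*(i) each star of level $k$ contains an island of level $k$ and has diameter at most $b\ell_k/2$;*

*(ii) distinct stars of level $k$ are at distance at least $2\ell_{k+1}/b$;*

*(iii) $U$ contains at most half the sites of $R$.*

*In particular, $(R,U)$ is a $(b,n)$-box.*

*Proof.* By induction on $k$, we construct for each island $J$ of level $k$ a star $O_J\supset J$ of diameter at most $b\ell_k/2$. Its *halo* $H_J$ is the set of sites of $R$ within $\ell^\infty$ distance $1$ of $O_J$. We will ensure that
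$$\text{each halo of level less than $k$ is contained in $O_J$ or disjoint from it.} \tag{3}$$

Once constructed, halos of level $j$ have diameter at most $b\ell_j/2+2d\le b\ell_j$. Distinct halos of level $j$ are therefore at distance at least
$$\ell_{j+1}/a-2b\ell_j\ge2\ell_{j+1}/b. \tag{4}$$

*Choosing the centre.* Start with any $c\in J$ and $\rho=2a\ell_k$. Then
$$|x-c|\le\rho-\ell_k\quad\text{for all }x\in J. \tag{5}$$
As long as some face of $R$ is at positive distance at most $\rho$ from $c$, project $c$ onto that face and double $\rho$. This preserves (5).

After at most $m$ moves we have $\rho\le2^{d+1}a\ell_k=b\ell_k/4$. Opposite faces are at distance at least $n/a-1>b\ell_k$. So no coordinate of $c$ moves twice, and the procedure stops after at most $m$ moves. At the end $\rho\le b\ell_k/4$, and each face either contains $c$ or is at distance more than $\rho$ from $c$.

*Defining the star.* A *free step* goes from a site of $R$ to a neighbour closer to $c$. A *taxed step* goes between any two sites of one halo of level less than $k$. Let $O_J$ be the set of sites reachable from $J$ by zero or more such steps. Then (S1) and (3) hold.

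*Bounding the star.* Let $y\in O_J$, and take a path from some $x\in J$ to $y$ with as few steps as possible. Assign to each taxed step a halo that permits it. No halo is used twice, since otherwise the path could be shortened.

Let $\Lambda$ be the total $\ell^1$ length of the path, and $\Lambda'$ the total length of its taxed steps. By (4), at most $1+b\Lambda/\ell_{j+1}$ steps use halos of level $j$. Hence
$$\Lambda'\le\sum_{j<k}b\ell_j\Big(1+\frac{b\Lambda}{\ell_{j+1}}\Big)\le\frac{2b}{\Gamma^2}\,\ell_k+\frac{2b^2}{\Gamma^2}\,\Lambda\le\frac{\ell_k+\Lambda}2 .$$
Each of the $\Lambda-\Lambda'$ free steps decreases the distance to $c$ by $1$. Using (5),
$$|y-c|\le|x-c|+\Lambda'-(\Lambda-\Lambda')\le\rho .$$
So $O_J$ has diameter at most $2\rho\le b\ell_k/2$ and satisfies (S2). This completes the construction.

*The union.* Stars of equal level are apart by (4), since $2\ell_{k+1}/b>d$. By (3), a star is either contained in or apart from any given star of higher level. Discard every star contained in one of higher level, and let $U$ be the union of the rest. Then $U$ is wrapped, contains $C$, and satisfies (i) and (ii).

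For (iii), consider an axis-parallel line of $R$, with $s\ge n/a$ sites. It meets at most $1+bs/\ell_{k+1}$ stars of level $k$, each in at most $b\ell_k$ sites. Summing over the levels with $\Gamma\ell_k\le n$, it contains at most $2bn/\Gamma+2b^2s/\Gamma^2\le s/2$ sites of $U$. ∎

## 4. Growing a box

### 4.1 Deterministic steps

Let $R$ have sides $s_1,\dots,s_m$. A *corner box* of $R$ is a sub-box with sides $\lceil s_i/4\rceil$ that shares a corner with $R$. If $(R,C)$ is an $(a,n)$-box, a **child** is a corner box $Q$ such that $(Q,C\cap Q)$ is an $(a,n/4)$-box.

**Lemma 7.** *Let $m\ge2$, $a\le a_*$ and $n\ge4$. Every $(a,n)$-box has a child. If $n\ge\Gamma$, it has two disjoint children.*

*Proof.* All corner boxes have sides between $n/(4a)$ and $n/4$. If $n<\Gamma$, then $C=\emptyset$ and every corner box is a child.

Let $n\ge\Gamma$. The $2^m\ge4$ corner boxes are at mutual distance at least $\min_i(s_i-1)/2\ge n/(4a)$. A corner box is a child if it avoids the islands whose level $k$ satisfies $n/4<\Gamma\ell_k\le n$.

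There is at most one such level. It has at most one island, because $\ell_{k+1}/a>\Gamma n/(4a)>dn$. That island has diameter at most $an/\Gamma<n/(4a)$, so it meets at most one corner box. ∎

**Lemma 8 (extension).** *Let $1\le t<m$ and $4a\le a_*$. Let $(R,C)$ be an $(a,n)$-box with a child $Q$. There is a list of at most $dn$ conditions on $A$, called tests and determined by $R,C,Q$, with the following properties.*

*(i) If $(Q,C\cap Q)$ is $t$-clear and all tests hold, then $(R,C)$ is $t$-clear.*

*(ii) Each test requires an $(m-1)$-dimensional $(4Ka,n)$-box, lying in a layer of $R$, to be $(t-1)$-clear for the seeds in that layer.*

*(iii) If $t=1$, all tests hold for every $A$.*

*Proof.* Enlarge $Q$ to $R$ one coordinate at a time. It suffices to treat one enlargement with at most $n$ tests. Up to symmetry, it takes $Q'=F\times[0,u]$ to $Q''=F\times[0,v]$, where $u\le v<n$.

The pair $(Q'',C\cap Q'')$ is a $(4a,n)$-box. Let $U$ be the wrapped set that Lemma 6 gives for it. For $0\le j<v$ put $V^j=U_j\cup U_{j+1}$. This set is wrapped in $F$ by Lemma 4(a).

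Projecting two adjacent layers onto $F$ decreases distances by at most $1$. So Lemma 6(i,ii) shows that $(F,V^j)$ is a $(4Ka,n)$-box. The $j$th test is that $(F,V^j)$ be $(t-1)$-clear for the seeds $A_{j+1}$. This gives (ii). It also gives (iii), since $Z^0(F,V^j)=V^j$ does not cross $F$.

Now suppose that $(Q',C\cap Q')$ is $t$-clear and that the tests hold. Put $Z=Z^t(Q'',C\cap Q'')$, which is $t$-stable off $U$. We show by induction on $j$ that $Z_j\subset U_j$.

*The bottom layer.* By monotonicity $Z\cap Q'\subset Z^t(Q',C\cap Q')$, so $Z\cap Q'$ does not cross $Q'$. A component of $Z$ that meets layer $0$ therefore does not reach layer $u$. It lies in $Q'$ and does not cross $Q''$. By Lemma 5 it lies in $U$. Thus $Z_0\subset U_0$.

*The next layer.* Suppose $Z_j\subset U_j$. By Lemma 4(b), $Z_{j+1}$ is $(t-1)$-stable off $V^j$. Any seed in $Z_{j+1}$ is closed, and so lies in $V^j$. By (2),
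$$Z_{j+1}\subset Z^{t-1}(F,V^j).$$
By the test and Lemma 5, the right side is contained in $V^j$. Lemma 4(c) now gives $Z_{j+1}\subset U_{j+1}$.

Hence $Z\subset U$, and $Z$ does not cross $Q''$. ∎

**Corollary 9.** *Let $m\ge2$ and $4a\le a_*$. If $(R,U)$ is an $(a,n)$-box and $U$ is wrapped in $R$, then $R\setminus U$ is connected.*

*Proof.* Pass to a child repeatedly until reaching an $(a,1)$-box. This is a single site $x\notin U$, and it is $1$-clear for $A=\{x\}$. By Lemma 8(i,iii), $(R,U)$ is also $1$-clear for $A=\{x\}$. By Lemma 5, the threshold-$1$ dynamics started from $x$, with $U$ closed, occupies all of $R\setminus U$. ∎

### 4.2 The probability of being clear

Fix $1\le r<d$ and put $\kappa=d-r+1\ge2$. Let each site be a seed independently with probability $p\in(0,1]$. For $1\le t\le r$ put $a_t=4(4K)^{r-t}$. Then $a_{t-1}=4Ka_t$ for $t\ge2$, and $4Ka_1\le a_*$.

Let $f_t(n)$ be the maximum, over all $(a_t,n)$-boxes of dimension $t+d-r$, of the probability of not being $t$-clear. Here the closed set is deterministic.

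**Proposition 10.** *There are constants $B_t$, depending only on $d$, such that*
$$f_t(n)\le\exp\big(-n^{8^{-t}}\big)\quad\text{for all }n\ge N_t,$$
*where $N_1=B_1/p$ and $N_t=\exp^{(t-1)}(B_tp^{-1/\kappa})$ for $2\le t\le r$.*

*Proof.* **The case $t=1$.** Take $U$ from Lemma 6. By Corollary 9, $R\setminus U$ is connected. So one seed in $R\setminus U$ gives $Z^1(R,C)\subset U$, and the box is then $1$-clear. By Lemma 6(iii),
$$f_1(n)\le\exp(-\mu pn^\kappa),\qquad \mu=a_1^{-\kappa}/2. \tag{6}$$
This is at most $e^{-n}$ for $n\ge1/(\mu p)$.

**Two recursions.** Let $t\ge2$ and assume the claim for $t-1$. An $(a_t,1)$-box is a single non-closed site, so $f_t(1)=1-p$. All events in Lemma 8 are increasing in $A$. By Harris's inequality, which says that increasing events are positively correlated under a product measure,
$$1-f_t(n)\ge\big(1-f_t(n/4)\big)\big(1-f_{t-1}(n)\big)^{dn}\qquad(n\ge4). \tag{7}$$
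Two disjoint children are clear independently. A union bound over the tests of both gives
$$f_t(n)\le f_t(n/4)^2+2dn\,f_{t-1}(n)\qquad(n\ge\Gamma). \tag{8}$$

**Nucleation.** Put $\theta=\inf_n(1-f_t(n))$. We claim that
$$1/\theta\le\exp^{(t-1)}\big(O(p^{-1/\kappa})\big). \tag{9}$$

Suppose $t=2$, and let $g(x)=-\log(1-e^{-x})$, a decreasing function. By (6) and (7),
$$\log\frac1\theta\le\log\frac1p+d\sum_{j\ge1}4^jg(\mu p4^{j\kappa})\le\log\frac1p+\frac{4d}3\int_0^\infty g(\mu px^\kappa)\,dx=O(p^{-1/\kappa}).$$
The last step uses the substitution $x=p^{-1/\kappa}z$ and the finiteness of $\int_0^\infty g(\mu z^\kappa)\,dz$.

Suppose $t\ge3$, and let $n_0$ be the least power of $4$ with $n_0\ge N_{t-1}$. If all sites of a box are seeds, then $Z^t(R,C)=C$, which does not cross $R$ by Lemma 6. So $1-f_t(n)\ge p^{n_0^d}$ for $n\le n_0$.

By the induction hypothesis, $\prod_{n>n_0}(1-f_{t-1}(n))^{dn}$ is bounded below by a positive constant depending only on $d$. So (7) gives $\log(1/\theta)=O\big(N_{t-1}^d\log(2/p)\big)$, which implies (9).

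**Amplification.** Let $n=4^j$ with $\sqrt n\ge\max(\Gamma,N_{t-1})$, and put $h=\lfloor j/2\rfloor$. Then $n/4^h\ge\sqrt n$ and $2^h\ge n^{1/4}/2$. The map $x\mapsto x^2$ is increasing and $2$-Lipschitz for $0\le x\le1$. Iterating (8) $h$ times therefore gives
$$
\begin{aligned}
f_t(n)&\le(1-\theta)^{2^h}+\sum_{i=0}^{h-1}2^i\,\frac{2dn}{4^i}\,f_{t-1}(n/4^i)\\
&\le\exp\big(-\theta n^{1/4}/2\big)+4dn\exp\big(-n^{4\cdot8^{-t}}\big).
\end{aligned}
$$
This is at most $\exp(-n^{8^{-t}})$ if, in addition, $n\ge\theta^{-8}$ and $n$ exceeds a constant. By (9), all these requirements hold for $n\ge N_t$ once $B_t$ is large enough. ∎

## 5. Proof of Theorem 1

Let $C$ and $A$ be independent Bernoulli subsets of $\mathbb Z^d$, with densities $q$ and $p/(1-q)\ge p$. Declaring $C$ closed and $A\setminus C$ occupied gives the initial configuration.

**The closed set is sparse.** Put $C_0=C$ and
$$C_{k+1}=\{x\in C_k:\ 4\ell_k<|x-y|\le\ell_{k+1}\text{ for some }y\in C_k\}.$$
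Two points of $C_k\setminus C_{k+1}$ are at distance at most $4\ell_k$ or more than $\ell_{k+1}$. Since $\ell_{k+1}\ge8\ell_k$, this set splits into classes of diameter at most $4\ell_k$, at mutual distances more than $\ell_{k+1}$. These are the islands of level $k$.

The event $\{x\in C_k\}$ depends only on the sites within distance $\ell_1+\dots+\ell_k\le2\ell_k$ of $x$. So $\pi_k=\mathbb P(0\in C_k)$ satisfies $\pi_{k+1}\le(3\ell_{k+1})^d\pi_k^2$. Hence
$$\pi_k\le(Dq)^{2^k},\qquad D=\prod_{j\ge1}(3\ell_j)^{d2^{-j}}<\infty .$$
From now on assume $q\le1/(2D)$.

**Large boxes are clear.** For $n\ge\Gamma$ let $R_n=[-n/2,n/2)^d$, and let $k(n)$ be the least $k$ with $\Gamma\ell_k>n$. If $C_{k(n)}$ misses $R_n$, then $(R_n,C\cap R_n)$ is a $(4,n)$-box.

Let $G_n$ be the event that $C_{k(n)}$ misses $R_n$ and that this box is $r$-clear. Since $a_r=4$, conditioning on $C$ gives
$$\mathbb P(G_n^c)\le n^d\,2^{-2^{k(n)}}+\exp\big(-n^{8^{-r}}\big)\qquad\text{for }n\ge\max(\Gamma,N_r). \tag{10}$$
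As $\log\ell_k=O(k^2)$, the index $k(n)$ is at least of order $\sqrt{\log n}$. So the right side of (10) decays faster than any power of $n$. By the Borel–Cantelli lemma, almost surely $G_n$ holds for all large $n$.

On $G_n$, let $U$ be given by Lemma 6 with $a=4$. By Lemma 5, the dynamics inside $R_n$ occupies all of $R_n\setminus U$. This holds for the modified rule, and hence also for the standard rule. By Corollary 9 and Lemma 6(iii), $R_n\setminus U$ is connected and has at least $n^d/2$ sites.

**Part (a).** Let $E$ be the event that $\operatorname{dist}(0,C_k)>2K\ell_k$ for all $k\ge0$. Then
$$\mathbb P(E^c)\le\sum_{k\ge0}(5K\ell_k)^d(Dq)^{2^k}=O(q).$$
On $E\cap G_n$ we have $0\notin U$, by Lemma 6(i). So, almost surely on $E$, the origin lies in arbitrarily large connected sets of eventually occupied sites. This proves (a).

**Parts (b) and (c).** On $G_n$, run the dynamics inside $R_n$ with the rule under consideration. It stops within $n^d$ steps. If it occupies the origin, then $T\le n^d$.

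Otherwise, let $W$ be the component of the origin in the set it leaves unoccupied. Then $W$ lies in a single star, so its diameter is at most $2Kn/\Gamma<n/10$. All neighbours of $W$ outside $W$ therefore lie in $R_n$ and are already occupied. It follows that the dynamics on $\mathbb Z^d$ cannot occupy a first site of $W$ either. Thus $T=\infty$, and the never-occupied component of the origin in $\mathbb Z^d$ is the finite set $W$.

With translation invariance, this proves (b). It also shows that $\mathbb P(n^d<T<\infty)\le\mathbb P(G_n^c)$. For (c), take $n$ to be the least power of $4$ above $\max(\Gamma,N_r)$ and apply (10). For $r\ge2$ we have $n^d\le\exp^{(r-1)}(Bp^{-1/\kappa})$ when $B$ is large enough. ∎

## 6. Threshold $d$

We prove a more general statement, which also covers the Ising model. Give the sites independent, identically distributed thresholds $\tau_x\in\{0,1,\dots\}\cup\{\infty\}$. Start with nothing occupied, and occupy $x$ once it has at least $\tau_x$ occupied neighbours.

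**Proposition 11.** *Let $d\ge2$ and $c_0=(16d)^{1-d}/(4d)$. Suppose that*
$$\mathbb P(\tau_0=0)>0,\qquad\mathbb P(\tau_0\le d-1)\ge2p,\qquad\mathbb P(\tau_0>d)\le c_0p^d .$$
*Then the probability that the origin lies in an infinite connected set of eventually occupied sites tends to $1$ as $p\to0$, uniformly over such laws.*

### 6.1 Blocks

Put
$$q=c_0p^d,\qquad N=\lceil p^{-5/4}\rceil,\qquad R=[-2N,2N]^d .$$
The *block* at $v\in\mathbb Z^d$ is $Nv+R$. Each site lies in at most $5^d$ blocks.

Let $C$ and $A$ be Bernoulli sets of densities $q$ and $p$. For each $v$ and each $x\in Nv+R$, let $\xi_{v,x}$ be a Bernoulli variable with mean $5^{-d}\min\{p,\mathbb P(\tau_0=0)\}$. Take all of these to be independent. Define $\tau'_x$ by the first case that applies:
$$\tau'_x=\begin{cases}\infty&\text{if }x\in C,\\0&\text{if }\xi_{v,x}=1\text{ for some }v,\\d-1&\text{if }x\in A,\\d&\text{otherwise.}\end{cases}$$
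These thresholds are independent, and $\mathbb P(\tau'_x\le k)\le\mathbb P(\tau_x\le k)$ for all $k$. By monotonicity it suffices to treat $\tau'$.

Call the sites of $C$ closed. Call a set *filled* if all its non-closed sites are eventually occupied.

Write sites as $(y,h)$, with $y\in\mathbb Z^{d-1}$ and height $h\in\mathbb Z$. Put $L_y=\{y\}\times[-2N,2N]$. For $y\in[1,2N]^{d-1}$, call $(y,h)\in L_y$ *blocked* if one of the $d$ sites
$$(y,h),\ (y-e_1,h),\ \dots,\ (y-e_{d-1},h)$$
is closed.

A *chain* is a sequence of $k\ge0$ blocked sites $(y^1,h_1),\dots,(y^k,h_k)$ such that:

- $y^1\le\dots\le y^k$ coordinatewise;
- $h_0>h_1>\dots>h_k$, where $h_0=2N+1$;
- none of the open segments $\{y^l\}\times(h_l,h_{l-1})$, $1\le l\le k$, meets $A$.

The chain is *deep* if $h_k\le N$.

Call $R$ **good** if the following conditions hold for $(C,A)$ and for its images under all symmetries of the cube $R$.

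- (G1) The line $L_0$ has no closed site. For each $y\in[1,2N]^{d-1}$, the lines $L_y,L_{y-e_1},\dots,L_{y-e_{d-1}}$ together have at most one closed site.
- (G2) For each such $y$, the segment $\{y\}\times[-N,N]$ meets $A$.
- (G3) There is no deep chain.

Call $v$ good if its block is good, in the translated sense.

**Lemma 12.** *The probability that $R$ is good tends to $1$ as $p\to0$.*

*Proof.* It suffices to treat one orientation. Condition (G1) fails with probability
$$O(Nq+N^{d+1}q^2)=O\big(p^{d-5/4}+p^{(3d-5)/4}\big).$$
Condition (G2) fails with probability at most $(2N)^{d-1}e^{-pN}$. Both bounds tend to $0$.

For (G3), fix $k$ and the gaps $g_l=h_{l-1}-h_l\ge1$. There are $\binom{2N+k-1}k^{d-1}$ choices of $y^1\le\dots\le y^k$. The heights are distinct, the segments are disjoint, and $A$ is independent of $C$. So each choice is a chain with probability at most $(dq)^k\prod_l(1-p)^{g_l-1}$.

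A deep chain has $\sum_lg_l>N$, and hence $e^{-pN/2}\prod_le^{pg_l/2}\ge1$. Put $z=p/(16d)$. For small $p$,
$$dq\sum_{g\ge1}e^{pg/2}(1-p)^{g-1}\le\frac{4dq}p=z^{d-1}.$$
The expected number of deep chains is therefore at most
$$e^{-pN/2}\sum_{k\ge0}\left[\binom{2N+k-1}kz^k\right]^{d-1}\le e^{-pN/2}(1-z)^{-2N(d-1)}\le e^{-pN/2+4dNz}=e^{-pN/4}.$$
This tends to $0$. ∎

### 6.2 Growth in a good block

Put $P_i=\{x\in R:x_i=0\}$ and $S_i=\{x\in R:|x_i|\le N\}$.

**Lemma 13.** *If $R$ is good and $P_i$ is filled for all $i\ne j$, then $S_j$ is filled.*

*Proof.* By symmetry we may take $j=d$ and consider only $y\in[0,2N]^{d-1}$.

Let $\beta(y)$ be the minimum of $h_k-1$ over all chains with $y^k\le y$. We include the empty chain, which gives the value $2N$. Then $\beta$ is nonincreasing in $y$, and $N\le\beta\le2N$ by (G3).

Reflecting the last coordinate defines in the same way a nondecreasing function $\alpha$ with $-2N\le\alpha\le-N$. We show by induction on $|y|$ that the *window* $\{y\}\times[\alpha(y),\beta(y)]$ is filled. This proves the lemma.

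If some $y_i=0$, the window lies in $P_i$ and is filled. Otherwise, let $(y,h)$ be an unblocked site of the window. Its $d-1$ neighbours $(y-e_i,h)$ lie in earlier windows and are not closed, so they are eventually occupied. Thus $(y,h)$ becomes occupied if it lies in $A$, or if one of $(y,h\pm1)$ becomes occupied. Consequently, every segment of unblocked sites in the window that meets $A$ becomes occupied.

If the window has no blocked site, (G2) completes the induction step. Otherwise, by (G1), it has exactly one, say $(y,h)$.

The segment $\{y\}\times(h,\beta(y)]$ must meet $A$. If it did not, we could append $(y,h)$ to a chain attaining $\beta(y)$ and obtain $\beta(y)\le h-1$, a contradiction. Likewise $\{y\}\times[\alpha(y),h)$ meets $A$. So both segments are nonempty and become occupied.

Finally, suppose $(y,h)$ is not closed. By (G1), exactly one of the sites $(y-e_i,h)$ is closed. The other $d-2$ are eventually occupied, and so are both sites $(y,h\pm1)$. These $d$ neighbours occupy $(y,h)$. ∎

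### 6.3 Conclusion

*Proof of Proposition 11.* Call $v$ *full* if $Nv+S_i$ is filled for every $i$.

Suppose $v$ is good and has a full neighbour in every direction $i\ne j$. Since $P_i\subset\pm Ne_i+S_i$, the sets $Nv+P_i$ with $i\ne j$ are filled. By Lemma 13, $Nv+S_j$ is filled, and it contains $Nv+P_j$. Now all $d$ sets $Nv+P_i$ are filled, so Lemma 13 applies in every direction. Thus:

> A good $v$ with full neighbours in $d-1$ different directions is full.

Call $v$ a *seed* if $\xi_{v,x}=1$ for all $x\in Nv+R$. Seeds are full. They form a Bernoulli set of positive density, independent of the set of good $v$.

Goodness is independent on sets at $\ell^\infty$ distance at least $5$. By the theorem of Liggett, Schonmann and Stacey [LSS], for every $\delta>0$ such a field dominates a product measure of density $1-\delta$, provided its marginals are close enough to $1$.

Fix $0<\delta\le q_0$. By Lemma 12, for small $p$ the set of $v$ that are not good can be coupled inside a Bernoulli set $C'$ of density $\delta$, independently of the seeds. Run the modified threshold-$(d-1)$ dynamics on the blocks, with these seeds and with closed set $C'$. Every $v$ that it occupies is good and full.

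By Theorem 1(a), with probability at least $1-B\delta$ there is an infinite connected set of good, full $v$ containing $0$. For neighbours $v,v'$ in this set, the segment from $Nv$ to $Nv'$ is filled. By (G1) it has no closed site. The union of these segments is an infinite connected set of eventually occupied sites that contains the origin. Since $\delta$ is arbitrary, the proposition follows. ∎

*Proof of Theorem 2.* (a) Give threshold $0$ to initially occupied sites, $\infty$ to closed sites and $d$ to empty sites. Apply Proposition 11 with $p/2$ in place of $p$, taking $c_1=2^{-d}c_0$. Together with (1), this gives
$$(q/c_2)^{1/d}\le p_c(q)\le(q/c_1)^{1/d}\qquad\text{for all small }q .$$

(b) Write the density of initially occupied sites as $2p$. Construct $C$, $A$ and $\xi$ as in Section 6.1, but with the given $q$, with $N=\lceil dp^{-1}\log(1/p)\rceil$, and with each $\xi_{v,x}$ of mean $5^{-d}p$. Initially occupy each non-closed $x$ that lies in $A$ or has some $\xi_{v,x}=1$. The original model dominates this one.

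Now call $R$ good if it has no closed site and satisfies (G2) in all orientations. This fails with probability $O(qN^d+N^{d-1}p^d)$, which tends to $0$.

A good block has no blocked sites. In that case the proof of Lemma 13 occupies each empty site using one neighbour in each direction, so it is valid for the modified rule. The rest of the proof of Proposition 11 is unchanged and gives $\psi\to1$. The bound (1) holds for the modified rule by monotonicity, so $p_c(q)=q^{1/d+o(1)}$. ∎

*Proof of Corollary 3.* By monotonicity in $M$ we may assume $M_d<M<2$. Let $\tau_x$ be the least integer $k\ge0$ with $2k-2d+M+\varepsilon\zeta_x\ge0$. Every site occupied by the dynamics with these thresholds has spin $+1$ at $M$.

We have $\mathbb P(\tau_0=0)>0$. As $\varepsilon\to0$,
$$\mathbb P(\tau_0\le d-1)=\exp\Big(-\frac{(2-M)^2+o(1)}{2\varepsilon^2}\Big),\qquad\mathbb P(\tau_0>d)=\exp\Big(-\frac{M^2+o(1)}{2\varepsilon^2}\Big).$$
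The condition $M>M_d$ means that $M^2>d(2-M)^2$. So for small $\varepsilon$, Proposition 11 applies with $2p=\mathbb P(\tau_0\le d-1)$, which tends to $0$. ∎
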